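\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Data}[Theorem]{Data}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bg}{\mathbf g}
\newcommand{\sRHom}{R\mathcal Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
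\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The weak Fr\"oberg conjecture]{The weak Fr\"oberg conjecture and Fr\"oberg's conjecture for commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S=\kk[x_1,\dots,x_n]$, where $\kk$ is any field, and let $I$ be generated by forms of degrees $d_1,\dots,d_r$. Fr\"oberg conjectured that, for general forms, the Hilbert series of $S/I$ is $\prod_i(1-z^{d_i})/(1-z)^n$, truncated at its first non-positive coefficient. We prove that this series is a coefficientwise lower bound for every $I$. This statement is known as the weak Fr\"oberg conjecture. We deduce it from a proof of Fr\"oberg's conjecture with the forms replaced by commuting square matrices of forms. Both results hold for all $n$, $r$, and $d_i$, in every characteristic. For ordinary general forms whose degrees are large and in any fixed proportion, we also show that the bound is attained outside a short interval of degrees. The proofs use a translation invariant t-structure on a category of diagrams of sheaves on an abelian variety.
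\end{abstract}

\maketitle

\section{Introduction}

Let $S=\kk[x_1,\dots,x_n]$ be a polynomial ring over a field, and let $d_1,\dots,d_r$ be positive integers. Define integers $\chi(t)$ by
$$\sum_t\chi(t)z^t=\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^n}.$$
Let $\rho$ be the least $t\ge0$ with $\chi(t)\le 0$, or $\infty$ if there is none. Put $\Fr(t)=\chi(t)$ for $t<\rho$ and $\Fr(t)=0$ for $t\ge\rho$. Fr\"oberg \cite{F} conjectured that $\Fr$ is the Hilbert function of $S/(f_1,\dots,f_r)$ when the $f_i$ are general forms of degrees $d_i$. In other words, general forms should have only Koszul relations for as long as this is numerically possible.

We came to this problem through the paper \cite{KV} of Kustin and Vraciu. They translate the Weak Lefschetz Property of a monomial complete intersection into the absence of non-Koszul relations of low degree on $n+1$ particular forms in $n$ variables. In positive characteristic the Frobenius map often produces such relations. The classification of the cases in which the property holds was completed in \cite{KMRR,LaC}. Fr\"oberg's conjecture is the underlying question about relations, asked for any number of forms.

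The conjecture is known for $r\le n$, for $n\le3$ \cite{F,An}, and for $r=n+1$ in characteristic zero \cite{St}. For forms of one degree $d$, it is known in degree $d+1$ \cite{HL}, for many large values of $r$ \cite{Ne}, in degree $d+2$ if $d>2$, and below degree $2d$ if $n$ is large \cite{BDL}. For arbitrary data, Fr\"oberg proved that the Hilbert function is at least $\Fr$ in the \emph{lexicographic} order. This gives no information beyond the degree of the first non-Koszul relation. There the Hilbert function differs from $\chi$ by an alternating sum of dimensions of Koszul homology groups, and the sign of that sum is not evident. The assertion that the inequality holds in \emph{every} degree is the weak Fr\"oberg conjecture; see Iarrobino \cite{Ia} and Chandler \cite{Ch}. It is part (1) of our main result.

\begin{Theorem}\label{main}
Let $\kk$ be any field, and let $n,r,d_1,\dots,d_r$ be any positive integers.
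\begin{enumerate}
\item If $f_1,\dots,f_r$ are forms of degrees $d_1,\dots,d_r$, then
$$\dim\big(S/(f_1,\dots,f_r)\big)_t\ge\Fr(t)\quad\text{for all }t.$$
\item There are $N\ge1$ and commuting $N\times N$ matrices $\varphi_1,\dots,\varphi_r$, the entries of $\varphi_i$ being forms of degree $d_i$, such that
$$\dim\big(S^N/(\varphi_1S^N+\dots+\varphi_rS^N)\big)_t=N\cdot\Fr(t)\quad\text{for all }t.$$
\end{enumerate}
\end{Theorem}

Corollary \ref{cor} records the resulting bounds on lengths, socle degrees, and linear systems with fat base points. The full conjecture says that one may take $N=1$ in (2) when $\kk$ is infinite, and we do not prove this. The matrices can, however, be replaced by forms at a small cost, even when the degrees are far apart.

\begin{Theorem}\label{window}
Let $2\le n\le r$ and $\eta=1-\frac1{4n-4}$. There is a constant $C=C(n,r)$ with the following property. If $CD^{\eta}<d_i\le D$ for all $i$, then general forms of degrees $d_i$ over an infinite field satisfy
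$$\dim\big(S/(f_1,\dots,f_r)\big)_t=\Fr(t)\quad\text{whenever }|t-\rho|>CD^{\eta}.$$
\end{Theorem}

The argument has four parts.

\smallskip\noindent{\bf (1)} In Section 2 we show that the only obstruction to maximal rank for a general matrix of sections is a subobject. For vector spaces this is the basic theorem on noncommutative rank \cite{CB,FR,IQS}, and our proof adapts the tangent space and Wong sequence arguments from that theory. We need the result in a noetherian abelian category.

\smallskip\noindent{\bf (2)} The Koszul complex is the total complex of a cubical diagram. In Section 3 we tilt once in each direction of the cube, and obtain a t-structure for which the Koszul complex on general matrices is an exact functor. The models for this step are the constant families of t-structures of Abramovich and Polishchuk \cite{AP} and the work of Y.~Liu \cite{Liu}.

\smallskip\noindent{\bf (3)} On an abelian variety the t-structure is invariant under translations. In Section 4 we average over translations and conclude that, in a fixed degree, a cokernel and a non-Koszul relation cannot both occur. Section 5 deduces Theorem \ref{main} by covering projective space with a product of elliptic curves. We took the idea of using this cover, together with invariance under $\operatorname{Pic}^0$, from C.~Li's construction of stability conditions \cite{Li}. The line bundle we use on it is modelled on those of Eisenbud and Schreyer \cite{ES}.

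\smallskip\noindent{\bf (4)} Sections 6 and 7 prove Theorem \ref{window} by differentiating with respect to the coefficients of the forms. They are not needed for Theorem \ref{main}. Section 6 is in the spirit of the approximation of commutative rank in \cite{BJP}. Section 7 uses the method of Ein, K\"uchle, and Lazarsfeld \cite{EKL}.

\medskip
We write $m=n-1$, $\fm=(x_1,\dots,x_n)$, $[r]=\{1,\dots,r\}$, and $d_\sigma=\sum_{i\in\sigma}d_i$. If $r\le n$ or $n=1$, then Theorem \ref{main} follows from semicontinuity and the example of powers of variables. We therefore assume that $2\le n\le r$. Deleting one of the $d_i$ cannot decrease $\rho$, so
\begin{equation}\label{rho}
\rho\le d_\tau-n+1\quad\text{whenever }|\tau|=n.
\end{equation}
We also assume that $\kk$ is algebraically closed. This loses nothing: Hilbert functions are unchanged by field extension, and in Theorem \ref{main}(2) one may restrict scalars from a finite extension.

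\section{Maximal rank in a noetherian category}

\begin{Data}\label{data}
Let $X$ be an abelian variety of dimension $m\ge1$, with translations $t_x$ and dual $\hat X=\operatorname{Pic}^0(X)$. Let $L_1,\dots,L_r$ be ample, globally generated line bundles on $X$. For $0\le i\le r$, an \emph{$i$-cube} is a family of coherent sheaves $P_\sigma$, indexed by $\sigma\subseteq[i]$, with compatible maps $P_\tau\to P_\sigma$ for $\sigma\subseteq\tau$. Let $\cD_i$ be the bounded derived category of $i$-cubes.
\end{Data}

Cubes are the coherent modules over $\cO_X\otimes\Lambda$, for a finite dimensional algebra $\Lambda$ of finite global dimension. Thus any two objects of $\cD_i$ have a perfect complex $\sRHom(P,Q)$ on $X$, whose hypercohomology is $\RHom(P,Q)$.

\begin{Definition}
The heart $\cB$ of a bounded t-structure on $\cD_i$ is \emph{admissible} if it is noetherian and there is a homomorphism $\delta$ from $K_0(\cD_i)$ to some lexicographically ordered $\mathbb Q^l$ such that
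\begin{itemize}
\item $\delta(E)>0$ for all non-zero $E\in\cB$, and
\item $\cB$ and $\delta$ are invariant under $t_x^*$ and $-\otimes\alpha$, for all $x\in X$ and $\alpha\in\hat X$.
\end{itemize}
\end{Definition}

Let $\Phi:D^b(X)\to D^b(\hat X)$ be the Fourier--Mukai equivalence \cite{Mu}. The derived fiber of $\Phi(E)$ at $\alpha$ is $R\Gamma(E\otimes\alpha)$, and $\Phi$ interchanges translations with twists by $\operatorname{Pic}^0$. Hence
$$\cB_0=\Phi^{-1}(\operatorname{Coh}\hat X)$$
is an admissible heart in $\cD_0$. For $\delta(E)$ we take the coefficients of the Hilbert polynomial of $\Phi(E)$.

The next lemma is a form of continuous global generation; compare \cite{PP}.

\begin{Lemma}\label{gen}
Let $E,E'$ belong to an admissible heart, and let $L$ be ample. Then $\Hom(E\otimes L,E'[j])=0$ for $j<0$. If a morphism $E\otimes L\to E'$ is non-zero, then so is the composite
$$E\xrightarrow{\ g\ }E\otimes L\otimes\alpha\longrightarrow E'\otimes\alpha$$
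for some torsion point $\alpha\in\hat X$ and some $g\in H^0(L\otimes\alpha)$.
\end{Lemma}

\begin{proof}
Put $H=\sRHom(E,E')$. The derived fibers $\RHom(E,E'\otimes\alpha)$ of $\Phi(H)$ lie in degrees $\ge0$. So $\Phi(H)$ is locally a complex of free modules in degrees $\ge0$. Now $\Phi(L)$ is a vector bundle, and
$$\Hom(E\otimes L,E'[j])=\Hom(\Phi(L),\Phi(H)[j]).$$
This vanishes for $j<0$. For $j=0$, a non-zero morphism is given on some open set by a non-zero map from $\Phi(L)$ to the free module in degree $0$. Torsion points are dense, so this map is non-zero on the fiber at a torsion point $\alpha$. That is, $H^0(L\otimes\alpha)\to\Hom(E,E'\otimes\alpha)$ is non-zero.
\end{proof}

For the rest of the section, fix $i\ge1$ and an admissible heart $\cB$ in $\cD_{i-1}$, and put $L=L_i$. By a \emph{section} we mean an element $g\in H^0(L\otimes\alpha)$ with $\alpha$ torsion. An object $P\in\cD_i$ has two faces in $\cD_{i-1}$: the face $P^-$, where $i\in\sigma$, and the face $P^+$, where $i\notin\sigma$. There is a map $P^-\to P^+$. Put
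$$P_0=P^+,\qquad P_1=P^-\otimes L^{-1},\qquad \theta(P)=\delta(P_0)-\delta(P_1).$$
For $P,Q\in\cD_i$ there is an exact sequence
\begin{multline*}
\Hom(P^-,Q^+[-1])\to\Hom(P,Q)\\ \to\Hom(P^-,Q^-)\oplus\Hom(P^+,Q^+)\to\Hom(P^-,Q^+).
\end{multline*}
The subcategories $\{P^+=0\}$ and $\{P^-=0\}$ form a semiorthogonal decomposition. By Lemma \ref{gen}, there are no morphisms of degree $\le0$ from the heart $\{P_1\in\cB\}$ of the first to the heart $\{P_0\in\cB\}$ of the second. Two such hearts can be glued \cite[Lemma 2.1]{CP}, so
$$\cP=\{P\in\cD_i: P_0,P_1\in\cB\}$$
is the heart of a bounded t-structure. The exact sequence identifies $\cP$ with the category of triples $(P_1,P_0,P_1\otimes L\to P_0)$. Exactness in $\cP$ is termwise, so $\cP$ is noetherian. Each section $g$ induces a map $g:P_1\to P_0\otimes\alpha$. By Lemma \ref{gen}, the subobjects of $P$ are the pairs $N_1\subseteq P_1$, $N_0\subseteq P_0$ with $gN_1\subseteq N_0\otimes\alpha$ for all sections $g$.

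\begin{Definition}
A \emph{probe} $\bg$ consists of sections $g_\nu\in H^0(L\otimes\alpha_\nu)$, for $1\le\nu\le s$, and roots of unity $q_{\mu\nu}$, for $\mu<\nu$. Take variables with $z_\nu z_\mu=q_{\mu\nu}z_\mu z_\nu$, and let $\cR$ be the sheaf of graded algebras with
$$\cR_u=\bigoplus_{a\in\mathbb N^s,\ |a|=u}\alpha^a z^a,\qquad\text{where }\alpha^a=\textstyle\bigotimes_\nu\alpha_\nu^{a_\nu}.$$
For $E\in\cB$, let $E\cR$ be the graded right $\cR$-module with components $E\otimes\cR_u\in\cB$. A \emph{submodule} is a family of subobjects of these components which is stable under right multiplication. For $P\in\cP$, left multiplication by $\sum g_\nu z_\nu$ is a module map of degree one,
$$G=G_P:P_1\cR\longrightarrow P_0\cR.$$
\end{Definition}

We sometimes use the language of elements for subobjects, as the embedding theorem permits. For $|a|=|b|$, write $a\prec b$ if the last non-zero entry of $b-a$ is positive. Let $Y\subseteq E\cR$ be a submodule. Take the part of $Y_{|a|}$ which involves only monomials $z^b$ with $b\succeq a$, and project it to the summand $E\otimes\alpha^a$. The image is $Y(a)\otimes\alpha^a$, for some $Y(a)\subseteq E$. These subobjects increase when $a$ increases componentwise. Put $\ini Y=\sum_aY(a)$.

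\begin{Lemma}\label{lead}
The submodules of $E\cR$ satisfy the ascending chain condition. For each submodule $Y$, the vectors $\delta(Y_u)/\rank\cR_u$ converge coordinatewise to $\delta(\ini Y)$.
\end{Lemma}

\begin{proof}
By Dickson's lemma, every sequence in $\mathbb N^s$ has a componentwise increasing subsequence. Given $Y^1\subsetneq Y^2\subsetneq\cdots$, choose $a_j$ with $Y^j(a_j)\ne Y^{j+1}(a_j)$. Along such a subsequence the objects $Y^j(a_j)$ strictly increase, which is impossible. For the same reason, a fixed $Y$ has only finitely many distinct $Y(a)$. Moreover $Y(a)=\ini Y$ once all entries of $a$ are large. The limit now follows from $\delta(Y_u)=\sum_{|a|=u}\delta(Y(a))$.
\end{proof}

The \emph{density} of a subquotient is $\dens(Y/Y')=\delta(\ini Y)-\delta(\ini Y')$. It is non-negative, and Lemma \ref{lead} shows that it is additive on exact sequences and unaffected by shifts of degree. A non-zero submodule of $E\cR$ has positive density. Each submodule $Y$ lies in a largest submodule $Y^{\rm sat}$ of the same density.

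We \emph{extend} a probe by adjoining variables at the end, one at a time. Let $z$ be a new variable, and denote the new objects by $\cR'$ and $G'$. For a submodule $Y'\subseteq E\cR'$, let $\gr_bY'\subseteq E\cR$ consist of the coefficients $y$ of the elements $yz^b+(\text{higher powers of }z)$ of $Y'$, with the twist attached to $z^b$ removed. These submodules increase with $b$, and $\ini Y'=\ini\gr_bY'$ for $b\gg0$. Looking at lowest terms in $z$, we get
\begin{equation}\label{gr}
\begin{gathered}
\gr_b\ker G'\subseteq\ker G,\qquad \im G\subseteq\gr_b\im G',\\
\text{and if $G$ is injective, then so is $G'$, and }\im G=\gr_b\im G'.
\end{gathered}
\end{equation}

Given $P\in\cP$, choose $\bg$ with $\ini(\im G)$ maximal. By \eqref{gr}, extending $\bg$ does not change the density of $\coker G$, and extending any probe cannot increase it. Two probes can be concatenated in either order, with isomorphic cokernels. So $\bg$ minimizes $\dens\coker G_P$ among all probes. Denote the minimum by $c(P)$, and call a probe \emph{optimal} for $P$ if it attains the minimum. Extensions of an optimal probe are optimal. Any probe has an extension which is optimal for finitely many given objects. For an optimal probe,
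\begin{equation}\label{kerdens}
\dens\ker G_P=c(P)-\theta(P).
\end{equation}

Let $\cF\subseteq\cP$ consist of the objects on which some probe, and hence every optimal probe, is injective. This class is closed under subobjects and extensions. Let $\cT$ consist of the objects with no non-zero map to an object of $\cF$.

\begin{Proposition}\label{torsion}
The pair $(\cT,\cF)$ is a torsion pair in $\cP$. If $0\ne T\in\cT$, then $c(T)=0$ and $\theta(T)<0$. An object lies in $\cF$ if and only if $\theta\ge0$ on all of its subobjects.
\end{Proposition}

\begin{proof}
Fix $P\in\cP$. We show that there is a smallest $T\subseteq P$ with $P/T\in\cF$, and that $c(T)=0$. Choose $W\subseteq P_0$ maximal subject to the following conditions, which hold for $W=0$:
\begin{itemize}
\item[(a)] the object $\bar P=(P_1,P_0/W)$ has $c(\bar P)=c(P)$;
\item[(b)] $W\subseteq N_0$ for every $N\subseteq P$ with $P/N\in\cF$.
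\end{itemize}
For a probe $\bg$ which is optimal for $\bar P$, put $Y=\ker G_{\bar P}$. Let $C(\bg)\subseteq P_1$ be the smallest subobject with $Y\subseteq C(\bg)\cR$.

Suppose that $\bg'$ extends $\bg$ by one variable and has kernel $Y'$. For $b\gg0$, the submodule $\gr_bY'$ lies in $Y\cap C(\bg')\cR$ and has the same density as $Y$. The image of $Y$ in $(P_1/C(\bg'))\cR$ therefore has density zero, and so is zero. Thus $C(\bg)\subseteq C(\bg')$. Choose $\bg$ with $C=C(\bg)$ maximal. We may then extend $\bg$ without changing $C$, and so assume that it is optimal for any further objects we meet.

Let $V\subseteq\bar P_0$ be the sum of the objects $g(C)\otimes\alpha^{-1}$, over all sections $g$. We claim that
\begin{equation}\label{tangent}
V\cR\subseteq(\im G_{\bar P})^{\rm sat}.
\end{equation}
Extend $\bg$ by a variable $z$ with section $g$ and relations $zz_\nu=q_\nu z_\nu z$. Let $\phi_q$ be the automorphism which multiplies $z^a$ by $q^a$. For $y\in Y$ we have $G'y=g\phi_q(y)z$. Hence
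$$g(\phi_qY)\otimes\alpha^{-1}\subseteq\gr_1\im G'\subseteq(\im G)^{\rm sat},$$
where the second inclusion follows from \eqref{gr} and optimality. As $q$ runs through all tuples of roots of unity, the functions $q\mapsto q^a$ are linearly independent. So $\sum_q\phi_qY$ is the direct sum of the projections of $Y$ to the monomial summands. It is a submodule of $C\cR$ whose initial object is $C$, and therefore it has the same density as $C\cR$. Applying $g$ gives \eqref{tangent}.

By \eqref{tangent}, the preimage of $V$ in $P_0$ satisfies (a). It also satisfies (b). Indeed, if $P/N\in\cF$, then $P/N$ is a quotient of $\bar P$ on which $G$ is injective; so $C\subseteq N_1$, and $V\subseteq N_0/W$. The maximality of $W$ gives $V=0$.

It follows that $T=(C,W)$ is a subobject of $P$ and that $Y=C\cR$. So $P/T\in\cF$, and we have just seen that $T\subseteq N$ whenever $P/N\in\cF$. In the exact sequence
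$$0\to\coker G_T\to\coker G_P\to\coker G_{P/T}\to0,$$
the last module is $\coker G_{\bar P}$. By (a), $c(T)=0$.

The minimality of $T$ and the closure properties of $\cF$ show that $T\in\cT$. If $P\in\cT$, then $P=T$. The remaining assertions follow from \eqref{kerdens}, because $G$ has a non-zero kernel on every non-zero object of $\cT$.
\end{proof}

\begin{Definition}
A \emph{test} for $L$ is a map $A:\cU\to\cU\otimes L$, where $\cU$ is a non-zero finite direct sum of line bundles from $\hat X$. It defines an exact functor $\cD_i\to\cD_{i-1}$,
$$P*A=\operatorname{cone}\big(A:P_1\otimes\cU\to P_0\otimes\cU\big).$$
\end{Definition}

\begin{Proposition}\label{test}
Given finitely many objects of $\cT$ and of $\cF$, there is a test such that $A:P_1\otimes\cU\to P_0\otimes\cU$ is an epimorphism in $\cB$ for the former and a monomorphism for the latter. One can arrange that $\gamma^*\cU\cong\cU$ for every automorphism $\gamma$ of $X$.
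\end{Proposition}

\begin{proof}
Take a probe which is optimal for all the objects, and $e\ge1$ with all $q_{\mu\nu}^e=1$ and $\alpha_\nu^e\cong\cO_X$. After adjoining central variables with zero sections, we may assume that the $\alpha_\nu$ generate the group of $e$-torsion points. The elements $z_\nu^e$ generate a central polynomial ring $\Pi$, and
$$\cR=\cU\otimes\Pi,\qquad\text{where }\cU=\bigoplus_{0\le a_\nu<e}\alpha^az^a.$$
Every $e$-torsion line bundle occurs equally often in $\cU$, so $\gamma^*\cU\cong\cU$.

Let $Z$ be a subquotient of some $E\cR$. A general linear form $\ell$ in the $z_\nu^e$ is injective on $Z$ in large degrees. To see this, use Lemma \ref{lead} to filter $Z$ so that, in each factor, all non-zero submodules have the same annihilator $\mathfrak p\subset\Pi$. If $\ell\notin\mathfrak p$, then $\ell$ is injective on the factor. If $\mathfrak p$ contains every $z_\nu^e$, then the factor vanishes in large degrees.

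Now let $Z=\coker G_P$, and choose general $\ell_1,\dots,\ell_s$ in succession, for all our objects $P$ at once. Let $A$ be the test obtained from $G$ by setting $\ell_1=\dots=\ell_{s-1}=0$ and $\ell_s=1$. On $\bar Z=Z/(\ell_1,\dots,\ell_{s-1})Z$, the form $\ell_s$ is bijective in large degrees. The cokernel of $A$ on $P$ is the sum of $e$ consecutive components of $\bar Z$ of large degree. Thus
$$\sum_u\delta(Z_u)w^u=\frac{p(w)}{(1-w^e)^s}$$
for a vector valued polynomial $p$ with $p(1)=\delta(\coker A)$. Comparing the growth of partial sums with Lemma \ref{lead}, we find that $\delta(\coker A)=e^sc(P)$. For $P\in\cT$ this is zero. For $P\in\cF$ it equals $\rank\cU\cdot\theta(P)$, so $\delta(\ker A)=0$.
\end{proof}

\section{A t-structure for which general matrices are exact}

\begin{Theorem}\label{hearts}
For $1\le i\le r$, there is an admissible heart $\cB_i$ in $\cD_i$ with the following property. Given finitely many $B\in\cB_i$, there is a test $A$ for $L_i$ such that every $B*A$ lies in $\cB_{i-1}$.
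\end{Theorem}

\begin{proof}
Apply Section 2 to $\cB=\cB_{i-1}$, and let $H^j$ denote cohomology with respect to $\cP$. By \cite{HRS}, the tilt
$$\cB_i=\{P: H^0P\in\cF,\ H^1P\in\cT,\ H^jP=0\text{ for }j\ne0,1\}$$
is the heart of a bounded t-structure. Proposition \ref{test} supplies the tests.

Put $\delta_i(P)=(\theta(P),\delta(P_0))$. By Proposition \ref{torsion}, $\delta_i$ is positive on the non-zero objects of $\cT[-1]$ and of $\cF$, and hence on those of $\cB_i$. Since $t_x^*L\otimes L^{-1}\in\hat X$, the heart $\cP$ and the function $\delta_i$ are invariant under $X$ and $\hat X$. The description of $\cF$ in terms of $\theta$ shows that $\cF$, $\cT$, and $\cB_i$ are invariant as well.

It remains to show that a chain of epimorphisms $Q^1\to Q^2\to\cdots$ in $\cB_i$ is eventually constant. The maps $H^1Q^j\to H^1Q^{j+1}$ are epimorphisms in $\cP$, so we may assume that they are isomorphisms. By the snake lemma, the objects $F^j=H^0Q^j\in\cF$ form a chain of epimorphisms in $\cB_i$ with the same kernels. Let $N^j$ be the kernel of $F^1\to F^j$ in $\cB_i$. There is an exact sequence in $\cP$,
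$$0\to H^0N^j\to F^1\to F^j\to H^1N^j\to0.$$
Choose probes $\bg_1,\bg_2,\dots$, each extending the one before, with $\bg_j$ optimal for $F^j$ and $H^1N^j$. For $\bg$ extending $\bg_j$, let $Y^j(\bg)$ be the kernel of
$$F^1_0\cR\longrightarrow\coker G_{F^j}.$$
The cokernel of this map is $\coker G_{H^1N^j}$, which has density zero. Hence
\begin{equation}\label{thetaj}
\delta(\ini Y^j(\bg))=\delta(F^1_0)-\theta(F^j).
\end{equation}
If $\bg'$ extends $\bg$ by one variable, then $\gr_bY^j(\bg')\subseteq Y^j(\bg)$, by the second line of \eqref{gr}. So $\ini Y^j(\bg')\subseteq\ini Y^j(\bg)$, and equality holds by \eqref{thetaj}. Therefore
$$\ini Y^j(\bg_j)=\ini Y^j(\bg_{j+1})\subseteq\ini Y^{j+1}(\bg_{j+1}).$$
This chain of subobjects of $F^1_0$ is eventually constant, and so is $\theta(F^j)$. After discarding initial terms, we may assume that all $\theta(N^j)=0$. Proposition \ref{torsion} then forces $H^1N^j=0$. The $F^j$ thus form a chain of epimorphisms in the noetherian category $\cP$.
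\end{proof}

From now on $\cD_r$ carries the t-structure with heart $\cB_r$. Given tests $A_i:\cU_i\to\cU_i\otimes L_i$ and $\alpha\in\hat X$, define an exact functor to complexes of vector spaces by
$$\FF(P)=R\Gamma\big(X,(P*A_r*\dots*A_1)\otimes\alpha\big).$$
For fixed $\cU_1,\dots,\cU_r$, the choices of $(A_1,\dots,A_r,\alpha)$ form an irreducible variety. We say that $\FF$ is \emph{general} if it comes from a general point of this variety.

\begin{Corollary}\label{exact}
Given finitely many objects of $\cD_r^{\ge0}$ and of $\cD_r^{<0}$, there are $\cU_1,\dots,\cU_r$ such that a general $\FF$ sends the former to degrees $\ge0$ and the latter to degrees $<0$. The isomorphism class of each $\cU_i$ can be taken to be invariant under all automorphisms of $X$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{hearts} for $i=r,\dots,1$, starting with the cohomology objects of the given objects and using the tests of Proposition \ref{test}. We arrive at finitely many $B\in\cB_0$. Each sheaf $\Phi(B)$ is locally free near a general $\alpha$, and there $R\Gamma(B\otimes\alpha)$ lies in degree $0$. This gives one functor with the required property. The property is open by semicontinuity.
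\end{proof}

\section{A dichotomy for the Koszul complex}

If $U$ is a complex of cubes of vector spaces and $\cM$ is a line bundle, then $U\otimes\cM$ is an object of $\cD_r$. The next lemma lets us replace a truncation by an object of this form.

\begin{Lemma}\label{average}
If $Q\in\cD_r^{\ge0}$ and $\cM$ is a line bundle, then $R\Gamma(X,Q\otimes\cM^{-1})\otimes\cM\in\cD_r^{\ge0}$.
\end{Lemma}

\begin{proof}
Let $N\in\cD_r^{<0}$, and put $N'=N\otimes\cM^{-1}$ and $Q'=Q\otimes\cM^{-1}$. Let $p_1,p_2,a:X\times X\to X$ be the projections and the addition. Since $(p_1,a)$ is an automorphism of $X\times X$, we have $Rp_{1*}a^*Q'=R\Gamma(Q')\otimes\cO_X$. Therefore
$$\RHom(N,R\Gamma(Q')\otimes\cM)=R\Gamma(X,H),\quad\text{where }H=Rp_{2*}\sRHom(p_1^*N',a^*Q').$$
The derived fiber of $H$ at $x$ is $\RHom(N,t_x^*Q\otimes\beta)$, with $\beta=\cM\otimes t_x^*\cM^{-1}\in\hat X$. The t-structure is invariant, so every fiber lies in degrees $\ge1$. The same is then true of the perfect complex $H$ and of $R\Gamma(X,H)$. Thus $\Hom(N,R\Gamma(Q')\otimes\cM)=0$ for all $N\in\cD_r^{<0}$.
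\end{proof}

For a simplicial complex $\Delta$ on $[r]$, let $\mathsf K_\Delta$ be the cube with $\kk$ at each $\sigma\in\Delta$, zero elsewhere, and identity maps between the copies of $\kk$. Write $\mathsf K_{\le m}$ when $\Delta$ consists of the sets with at most $m$ elements. Write $\mathsf P_\tau$ when $\Delta$ consists of the subsets of $\tau$.

\begin{Lemma}\label{serre}
Let $\iota:\mathsf P_\emptyset\to U$ be a morphism in the bounded derived category of cubes of finite dimensional vector spaces. Then one of the following holds:
\begin{enumerate}
\item $\iota$ factors through a bounded complex whose terms are sums of cubes $\mathsf P_\tau$ with $|\tau|>m$;
\item there is a morphism $U\to\mathsf K_{\le m}$ whose composite with $\iota$ is non-zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathsf I_\tau$ be the cube with $\kk$ at each $\sigma\supseteq\tau$. Then $\RHom(\mathsf P_\tau,U)=U_\tau$ and $\RHom(U,\mathsf I_\tau)=U_\tau^*$. The cube $\mathsf I_\emptyset/\mathsf K_{\le m}$ vanishes at sets with at most $m$ elements. So $\mathsf K_{\le m}$ has a finite injective resolution with $\mathsf I_\emptyset$ in degree $0$, and with sums of cubes $\mathsf I_\tau$, $|\tau|>m$, in positive degrees.

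Both $\Hom(\mathsf I_\sigma,\mathsf I_\tau)$ and $\Hom(\mathsf P_\sigma,\mathsf P_\tau)$ are $\kk$ if $\sigma\subseteq\tau$, and zero otherwise. We may therefore replace each $\mathsf I_\tau$ in the resolution by $\mathsf P_\tau$. We obtain a complex $Z$ with
$$\Hom(U,\mathsf K_{\le m})=\Hom(Z,U)^*,$$
naturally in $U$, and a triangle $Z\to\mathsf P_\emptyset\to Z^{>0}[1]$. If the composite $Z\to\mathsf P_\emptyset\to U$ is zero, then (1) holds. Otherwise $\Hom(Z,\mathsf P_\emptyset)\to\Hom(Z,U)$ is non-zero, and its transpose gives (2).
\end{proof}

Put $L_\sigma=\bigotimes_{i\in\sigma}L_i$.

\begin{Theorem}\label{dichotomy}
Let $\cM$ be a line bundle, and let $\Delta$ be a simplicial complex on $[r]$ with $\emptyset\in\Delta$. Assume that
\begin{itemize}
\item $\cM\otimes L_\sigma^{-1}$ is ample for $\sigma\in\Delta$, and
\item $H^j(\cM\otimes L_\sigma^{-1}\otimes\alpha)=0$ for $\sigma\notin\Delta$, $j<m$, and general $\alpha$.
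\end{itemize}
Put $K=\mathsf K_\Delta\otimes\cM$. Then there are $\cU_1,\dots,\cU_r$, as in Corollary \ref{exact}, such that a general $\FF$ satisfies
$$H^0\FF(K)=0\qquad\text{or}\qquad H^j\FF(K)=0\text{ for all }j\ne0.$$
One choice of the $\cU_i$ serves for finitely many pairs $(\cM,\Delta)$.
\end{Theorem}

\begin{proof}
Let $N\to K\to Q$ be the truncation triangle, with $N\in\cD_r^{<0}$ and $Q\in\cD_r^{\ge0}$. Put $U=R\Gamma(Q\otimes\cM^{-1})$. By adjunction, $K\to Q$ factors as
$$K\longrightarrow U\otimes\cM\longrightarrow Q,$$
where the first map comes from a morphism $\mathsf K_\Delta\to U$. Lemma \ref{average} gives $U\otimes\cM\in\cD_r^{\ge0}$. Apply Corollary \ref{exact} to $N$, $Q$, and $U\otimes\cM$, for all the given pairs at once. Let $\FF$ be general, and put $\cU=\bigotimes\cU_i$.

The cube which has $\cM$ at the single vertex $\sigma$ is sent by $\FF$ to
\begin{equation}\label{vertex}
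R\Gamma(\cM\otimes L_\sigma^{-1}\otimes\cU\otimes\alpha)[\,|\sigma|\,].
\end{equation}
Hence $\FF(K)$ lies in degrees $\le0$, and $H^0\FF(\mathsf P_\emptyset\otimes\cM)\to H^0\FF(K)$ is surjective. We also have
\begin{equation}\label{null}
\FF(\mathsf P_\tau\otimes\cM)=0\quad\text{if }|\tau|>m.
\end{equation}
Indeed, this is an open condition. It holds for $A_i=g_i\cdot\mathrm{id}$ with general $g_i\in H^0(L_i)$, because the Koszul complex on sections with no common zero is exact.

Apply Lemma \ref{serre} to $\mathsf P_\emptyset\to\mathsf K_\Delta\to U$. In case (1), it follows from \eqref{null} that the composite
$$H^0\FF(\mathsf P_\emptyset\otimes\cM)\longrightarrow H^0\FF(K)\longrightarrow H^0\FF(Q)$$
is zero. The first map is surjective, and the second is injective because $H^0\FF(N)=0$. So $H^0\FF(K)=0$.

In case (2), we obtain a map of cubes $\mathsf K_\Delta\to\mathsf K_{\le m}$ which factors through $U$ and is non-zero at $\emptyset$. It is then non-zero at every $\sigma\in\Delta$, so it is injective. Its cokernel is supported at vertices $\sigma\notin\Delta$ with $|\sigma|\le m$. For these vertices, \eqref{vertex} lies in degree $m-|\sigma|\ge0$. Therefore
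$$H^j\FF(K)\longrightarrow H^j\FF(\mathsf K_{\le m}\otimes\cM)$$
is injective for $j<0$. This map factors through $H^j\FF(U\otimes\cM)=0$. So $H^j\FF(K)=0$ for $j<0$.
\end{proof}

\section{Commuting matrices and the lower bound}

\begin{Data}\label{cover}
Let $E$ be an elliptic curve, and let $H$ be the pullback of $\cO(1)$ under $E\to E/\{\pm1\}=\PP^1$. Put $X=E^m$, and let
$$\pi:X\to(\PP^1)^m\to\operatorname{Sym}^m\PP^1=\PP^m=\operatorname{Proj}S.$$
This is a finite Galois cover whose group $\mathfrak G$ has order $2^mm!$. Put
$$L=\pi^*\cO(1)=H\boxtimes\dots\boxtimes H,\qquad L_i=L^{d_i},\qquad\cM_0=H\boxtimes H^2\boxtimes\dots\boxtimes H^m.$$
For a sheaf $\mathcal E$ on $X$, let $\Gamma_*(\mathcal E)$ be the graded $S$-module $\bigoplus_uH^0(\mathcal E\otimes L^u)$.
\end{Data}

Suppose that $\alpha\in\hat X$ is non-trivial on each factor. By the K\"unneth formula, the bundle $\cM_0\otimes L^u\otimes\alpha$ has no cohomology for $-m\le u\le-1$, and has only $H^m$ for $u<-m$. For $u\ge0$ it is ample, with $h^0=2^m(u+1)\cdots(u+m)$. So $\pi_*(\cM_0\otimes\alpha)$ is a $0$-regular vector bundle whose rank and number of sections are both $|\mathfrak G|$. It is globally generated, and therefore trivial:
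\begin{equation}\label{free}
\Gamma_*(\cM_0\otimes\alpha)\cong S^{|\mathfrak G|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
For $0\le t\le\rho$, the pair
$$\cM=\cM_0\otimes L^t,\qquad\Delta=\{\sigma:d_\sigma\le t\}$$
satisfies the hypotheses of Theorem \ref{dichotomy}. Choose $\cU_1,\dots,\cU_r$ for all these pairs, and put $\cU=\bigotimes\cU_i$. Fix a general $\alpha$. By \eqref{free},
$$M=\Gamma_*(\cM_0\otimes\cU\otimes\alpha)\cong S^N,\qquad N=|\mathfrak G|\rank\cU.$$
A test $A_i:\cU_i\to\cU_i\otimes L_i$ induces an $S$-linear endomorphism $\varphi_i$ of $M$ of degree $d_i$. The $\varphi_i$ commute, because the $A_i$ act on different tensor factors. Regard $M$ as a graded module over $\kk[y_1,\dots,y_r]$, with $y_i$ acting as $\varphi_i$. The complex $\FF(\mathsf K_\Delta\otimes\cM)$ is the part of degree $t$ of the Koszul complex of $\varphi_1,\dots,\varphi_r$ on $M$. It computes $\Tor^{\kk[y]}_j(M,\kk)_t$, and its Euler characteristic is $N\chi(t)$.

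Let the $A_i$ be general, and put $\bar M=M/\sum\varphi_iM$. By Theorem \ref{dichotomy}, for each $0\le t\le\rho$, either $\bar M_t=0$, or else the higher $\Tor$ groups vanish in degree $t$ and $\dim\bar M_t=N\chi(t)$. In particular, $\bar M_\rho=0$. Let $t_0\ge0$ be least with $\bar M_{t_0}=0$. Then $\Tor_1$ vanishes in degrees less than $t_0$. The minimal free resolution shows that $\Tor_j$ vanishes in degree $t_0$ for $j\ge2$. Hence
$$N\chi(t_0)=-\dim\Tor_1^{\kk[y]}(M,\kk)_{t_0}\le0,$$
and $t_0=\rho$. Since $\bar M$ is generated over $S$ in degree $0$, its Hilbert function is $N\cdot\Fr$. This proves (2).

Now let $f_1,\dots,f_r$ be arbitrary forms of degrees $d_1,\dots,d_r$. The maps $A_i=\pi^*f_i\cdot\mathrm{id}$ are tests on the same bundles $\cU_i$, and for them $\bar M=(S/(f_1,\dots,f_r))^N$. The function $\dim\bar M_t$ is upper semicontinuous on the vector space of all $(A_1,\dots,A_r)$. This proves (1).
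\end{proof}

\begin{Corollary}\label{cor}
\begin{enumerate}
\item Let $I$ be generated by forms of degrees $d_1,\dots,d_r$, with $S/I$ Artinian. Then $S/I$ has length at least $\sum_t\Fr(t)$, and its top socle degree is at least $\rho-1$.
\item Assume that $\kk$ has characteristic zero. Take any $r$ points of $\PP^{n-1}$ and integers $1\le\mu_i\le t$. The forms of degree $t$ which vanish to order at least $\mu_i$ at the $i$-th point, for all $i$, form a space of dimension at least $\Fr(t)$, where $d_i=t-\mu_i+1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Assertion (1) is immediate. By \cite{EI}, the space in (2) is dual to the part of degree $t$ of $S/(\ell_1^{d_1},\dots,\ell_r^{d_r})$, where the $\ell_i$ are the linear forms which correspond to the points.
\end{proof}

Assertion (2) is the lower bound in the Fr\"oberg--Iarrobino conjectures on fat points \cite{Ia,Ch}.

\section{Replacing matrices by forms}

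In the last two sections, $d_i\le D$ for all $i$, so that $\rho\le nD$ by \eqref{rho}. The constants implied by $O(\ )$ depend only on $n$ and $r$. We first separate the matrices, so that each can be varied on its own.

\begin{Proposition}\label{separate}
There are square matrices $\psi_i$ of forms of degree $d_i$, of some sizes $s_i$, such that, for all $t\le nD$,
$$\dim(\coker\psi_1\otimes_S\dots\otimes_S\coker\psi_r)_t\le\big(\Fr(t)+O(D^{m-1})\big)s_1\cdots s_r.$$
\end{Proposition}

\begin{proof}
Keep the bundles $\cU_i$ of Section 5, and let $A_i$ and $\beta_i\in\hat X$ be general. Put $\mathcal E_i=\cM_0\otimes\cU_i\otimes\beta_i$, and let $\psi_i$ be the matrix of $A_i$ on the free module $\Gamma_*(\mathcal E_i)$. Let $B=\bigotimes_S\Gamma_*(\mathcal E_i)$. For $\gamma=(\gamma_1,\dots,\gamma_r)\in\mathfrak G^r$ with $\gamma_1=1$, put
$$B_\gamma=\Gamma_*\Big(\bigotimes_i\gamma_i^*\mathcal E_i\Big),\qquad M_\gamma=\Gamma_*\Big(\cM_0\otimes\bigotimes_i\gamma_i^*(\cU_i\otimes\beta_i)\Big).$$
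Multiplication of sections gives a map $B\to\bigoplus_\gamma B_\gamma$. It is generically bijective by Galois theory, and so it is injective. A non-zero section of $\bigotimes_{i\ge2}\gamma_i^*\cM_0$ embeds $M_\gamma$ in $B_\gamma$. Both embeddings are compatible with the operators $\psi_i$ and $\gamma_i^*A_i$.

By the K\"unneth formula, the Hilbert functions of $B$, $\bigoplus B_\gamma$, and $\bigoplus M_\gamma$ agree up to $O(D^{m-1})\rank B$ in degrees at most $nD$. The same is therefore true of their quotients by the images of the $r$ operators. Finally, $\gamma_i^*\cU_i\cong\cU_i$, so the $\gamma_i^*A_i$ are again general tests on the $\cU_i$. By Section 5, the quotient of $M_\gamma$ has Hilbert function $\rank M_\gamma\cdot\Fr$.
\end{proof}

Let $M$ be a finitely generated graded $S$-module. Let $f=\sum c_gg$ be the generic form of degree $d$, where $g$ runs through the monomials, and put $\KK=\kk(c_g)$. The Hasse derivatives $\partial_g^{[j]}$ with respect to the $c_g$ act on $M_\KK=M\otimes\KK$. They commute with one another and with $S$. Let $J\subseteq M_\KK$ be the kernel of $f$. Let $J^{(k)}$ be the $\KK$-span of the derivatives of order at most $k$ of elements of $J$. This is a graded submodule. We put $J^{(-1)}=0$.

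\begin{Lemma}\label{osculate}
For all $k\ge0$, one has $\fm^{d+nk^2}J^{(k)}\subseteq fJ^{(k+1)}$.
\end{Lemma}

\begin{proof}
By induction, it suffices to show that, for $e\ge d+nk$,
$$\fm^eJ^{(k)}\subseteq fJ^{(k+1)}+\fm^{e-k}J^{(k-1)}.$$
Let $x,y$ be variables and let $h$ be a monomial of degree $d-1$. Put $\tau_g(\epsilon)=\sum_j\epsilon^j\partial_g^{[j]}$. The substitution $\Theta=\tau_{xh}(\epsilon y)\tau_{yh}(-\epsilon x)$ fixes $f$, so its coefficients preserve $J$. From $\tau_{xh}(\epsilon y)=\tau_{yh}(\epsilon x)\Theta$ we get
\begin{equation}\label{move}
y^j\partial_{xh}^{[j]}\kappa\equiv x^j\partial_{yh}^{[j]}\kappa\pmod{J^{(j-1)}}\qquad\text{for }\kappa\in J.
\end{equation}
Consider an element $w\,\partial_{g_1}^{[j_1]}\cdots\partial_{g_p}^{[j_p]}\kappa$, where $w$ is a monomial of degree $e$ and the $j_l$ are positive with sum $k$. If $x\mid g_l$ and $y^{j_l}\mid w$, then we may replace $(w,g_l)$ by $(w(x/y)^{j_l},g_ly/x)$. By \eqref{move}, this does not change the element modulo $\fm^{e-k}J^{(k-1)}$. It also preserves the monomial $\Omega=w\prod g_l^{j_l}$.

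Since $\deg\Omega\ge(k+1)d+nk$, there is a monomial $g$ of degree $d$ with $g^{k+1}\mid\Omega$. We claim that these moves can make every $g_l$ equal to $g$. Suppose that $y$ occurs less often in $g_l$ than in $g$. If $y^{j_l}\nmid w$, then $y$ occurs more often in some $g_{l'}$ than in $g$, because $g^k\mid\Omega$. In that case $w$ is divisible by the $k$-th power of another variable, and we exchange one $y$ in $g_{l'}$ for that variable. Repeat until $y^{j_l}\mid w$, and then exchange a surplus variable of $g_l$ for $y$. This process lowers $\sum_l\deg(g/\gcd(g,g_l))$, which proves the claim.

We end with a multiple of $g\,\partial_g^{[k]}\kappa$. Differentiating $f\kappa=0$ shows that $g\,\partial_g^{[k]}\kappa=-f\,\partial_g^{[k+1]}\kappa$.
\end{proof}

\begin{Proposition}\label{replace}
Put $b=\lceil D^{1/4}\rceil$ and $c=nb^2$. Let $M$ be a graded quotient of $S^\mu$, and let $\psi$ be an $s\times s$ matrix of forms of degree $d$. If $t\le nD$, then a general $f\in S_d$ satisfies
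$$\dim(M/fM)_{t+bc}\le\tfrac1s\dim(M\otimes\coker\psi)_t+O(\mu D^{m-1/4}).$$
\end{Proposition}

\begin{proof}
We may work with the generic form over $\KK$. Reduction modulo $x_1$ shows that, in degrees $O(D)$, the Hilbert function of a quotient of $S^\mu$ rises by at most $O(\mu D^{m-1})$ from one degree to the next. Hence, in degrees between $t$ and $t+bc$, the cokernel of $x_1^c\psi$ on $M^s$ has dimension at most $sh$, where
$$h=\tfrac1s\dim(M\otimes\coker\psi)_t+O(\mu bcD^{m-1}).$$
Put $u_k=t-d+kc$ and $a_k=\dim(M_\KK/J^{(k)})_{u_k}$. For $k<b$, Lemma \ref{osculate} shows that $x_1^c\psi$ induces a map
$$(M_\KK/J^{(k)})^s_{u_k}\longrightarrow(M_\KK/fJ^{(k+1)})^s_{u_{k+1}+d}.$$
Its cokernel has dimension at most $sh$. Since $J\subseteq J^{(k+1)}$, its target has dimension $s\big(a_{k+1}+\dim(M_\KK/fM_\KK)_{u_{k+1}+d}\big)$. Therefore
$$\dim(M_\KK/fM_\KK)_{t+(k+1)c}\le h+a_k-a_{k+1}.$$
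For some $k<b$ we have $a_k-a_{k+1}\le a_0/b=O(\mu D^{m-1/4})$. Use the bound on growth once more to pass to degree $t+bc$.
\end{proof}

\begin{Corollary}\label{approx}
General forms satisfy $\dim(S/(f_1,\dots,f_r))_t\le\chi(t)+O(D^{m-1/4})$ for $t\le\rho$.
\end{Corollary}

\begin{proof}
Start from Proposition \ref{separate} in degree $t-rbc$. Use Proposition \ref{replace} to replace the matrices by forms one at a time, taking for $M$ the tensor product of the other $r-1$ cokernels. Finally, $\Fr(t-rbc)=\chi(t)+O(bcD^{m-1})$.
\end{proof}

\section{The Hilbert function of general forms of large degree}

Now let $f_i=\sum_gc_{i,g}g$, for $1\le i\le r$, be generic forms over $\KK=\kk(c_{i,g})$, and write $S$ for $\KK[x_1,\dots,x_n]$. Choose $e=O(D^\eta)$ so that $\dim S_e$ exceeds the error term of Corollary \ref{approx} for each of the sequences $f_1,\dots,f_i$ with $i\ge n$. Put
$$e_j=2^{j+1}e\quad(0\le j\le m),\qquad\omega=e+ne_m.$$
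We assume that all $d_i>\omega$.

\begin{Lemma}\label{ann}
Let $N$ be a graded $S$-module with finite dimensional components. If $\dim N_{u+e}<\dim S_e$, then some non-zero form of degree $2e$ annihilates $N_u$.
\end{Lemma}

\begin{proof}
Choose $a\in N_u$ with $\dim S_ea$ maximal, and $0\ne w\in S_e$ with $wa=0$. For $a'\in N_u$ we have $wa'\in S_ea$. Otherwise $S_e(a+\lambda a')$ would have larger dimension for general $\lambda$. Hence $w^2a'=0$.
\end{proof}

The group $\mathbf G=\mathrm{GL}_n(\kk)\times(\kk^*)^r$ acts on the variables and the coefficients together, and carries each $f_i$ to a scalar multiple of itself. We also combine the substitutions $\Theta$ from the proof of Lemma \ref{osculate}, for all $i,x,y,h$, with an independent parameter $\epsilon$ for each. The result is an automorphism $\Theta=\sum_\lambda\epsilon^\lambda\Theta_\lambda$ of $S[[\epsilon]]$ which fixes the variables and all the $f_i$. The operator $\Theta_\lambda$ raises degrees by $|\lambda|$.

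\begin{Lemma}\label{bpf}
For $0\le j\le m$, let $W_j\subseteq S_{e_j}$ be a $\mathbf G$-stable $\KK$-subspace. Assume that $W_0\ne0$, and that
$$S_{e_j-|\lambda|}\,\Theta_\lambda W_j\subseteq W_{j+1}\qquad\text{for }j<m\text{ and }|\lambda|\le e_j.$$
Then the ideal generated by $W_m$ contains $\fm^{ne_m}$.
\end{Lemma}

\begin{proof}
It suffices to show that $W_m$ has no base points. Suppose that it has one. The base loci of $W_0,\dots,W_m$ form a descending chain of non-empty closed subsets of $\PP^m_\KK$ of dimension less than $m$. So those of some $W_j$ and $W_{j+1}$ share an irreducible component $Y$. Let $\sigma$ be the set of $i$ such that $f_i$ vanishes on $Y$. Let $V\supseteq Y$ be the generic complete intersection defined by these $f_i$.

Let $\mathcal V$ be the $\kk$-variety of pairs $(x,f)$, with $x\in\mathbb A^n\setminus0$, such that $f_i(x)=0$ for $i\in\sigma$. It is a vector bundle over $\mathbb A^n\setminus0$. The subvariety $\mathcal Y\subseteq\mathcal V$ determined by $Y$ is stable under the connected group $\mathbf G$. Consider the evaluation map
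$$(x,f)\mapsto\big(x,(f_i(x))_{i\notin\sigma}\big).$$
At a general point of $\mathcal Y$, the values $f_i(x)$ with $i\notin\sigma$ are non-zero, so the Lie algebra of $\mathbf G$ maps onto the tangent space of the target. The fiber of the evaluation map through this point is therefore transverse to $\mathcal Y$ in $\mathcal V$.

For fixed $x$, the substitution $\Theta$ translates the $f_i$ by arbitrary forms which vanish at $x$. Thus the values of the $\Theta_\lambda w$ are the Taylor coefficients of $w$ along the fiber. For $w\in W_j$ and $|\lambda|\le e_j$, they vanish on $\mathcal Y$. By transversality, every $w\in W_j$, restricted to $V$, has multiplicity greater than $e_j$ along $Y$.

Let $c$ be the codimension of $Y$ in $V$. We have $c>0$, because $W_j\ne0$ and the ideal of $V$ has no non-zero form of degree $e_j$. The variety $Y$ is a proper component of the intersection of $V$ with $c$ general members of $W_j$. B\'ezout's inequality \cite[\S\S12.3, 12.4]{Fu} gives
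$$(e_j+1)^c\deg Y\le e_j^c\deg V,$$
so $\deg Y<\deg V$. On the other hand, $V$ is the generic fiber of a family whose total space is a vector bundle over $\PP^m$. Its Chow groups are therefore generated by linear sections, and $\deg V$ divides $\deg Y$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}]
Put $I=(f_1,\dots,f_r)$. We first treat the degrees above $\rho$. By Corollary \ref{approx}, $\dim(S/I)_\rho<\dim S_e$. Lemma \ref{ann}, applied to the graded dual of $S/I$, gives a non-zero form of degree $2e$ in $I:\fm^{\rho-e}$. This ideal is stable under $\mathbf G$ and all the $\Theta_\lambda$. By Lemma \ref{bpf}, it contains $\fm^{ne_m}$. So $(S/I)_t=0$ for $t\ge\rho+\omega$.

For the degrees below $\rho$, put $t_i=\rho-i\omega$. We prove by induction that the higher Koszul homology of $f_1,\dots,f_i$ vanishes in degrees less than $t_i$. This is clear for $i\le n$. Let $i>n$, and put $B=S/(f_1,\dots,f_{i-1})$ and $J=(0:_Bf_i)$.

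The Koszul complex resolves $B$ in degrees less than $t_{i-1}$. By \eqref{rho}, $\Tor_n^S(B,\KK)$ vanishes in these degrees. Hence
\begin{equation}\label{socle}
B\text{ has no socle in degrees less than }t_{i-1}-n.
\end{equation}
For $t<t_{i-1}$, the number $\dim J_{t-d_i}$ is the excess of $\dim(B/f_iB)_t$ over the function $\chi$ for $d_1,\dots,d_i$. By Corollary \ref{approx}, it is less than $\dim S_e$. Put $v=t_{i-1}-1-d_i-e$ and
$$W_j=\{w\in S_{e_j}: wJ_u=0\text{ for all }u\le v+2e-e_j\}.$$
Lemma \ref{ann} gives $0\ne w\in S_{2e}$ with $wJ_v=0$. For $u<v$, the space $wJ_u$ is annihilated by $\fm^{v-u}$, so it is zero by \eqref{socle}. Thus $W_0\ne0$.

The $W_j$ are $\mathbf G$-stable. The automorphism $\Theta$ acts on $B[[\epsilon]]$ and preserves $J[[\epsilon]]$. Comparing terms of order at most $e_j$ in the identity
$$\Theta(w)\kappa=\Theta(w\,\Theta^{-1}\kappa),\qquad w\in W_j,\ \kappa\in J,$$
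we obtain the remaining hypothesis of Lemma \ref{bpf}. So $\fm^{ne_m}J_u=0$ for $u\le v-ne_m$, and then $J_u=0$ by \eqref{socle}. These are exactly the $u$ with $u+d_i<t_i$. The long exact sequence of Koszul homology completes the induction.

We conclude that $\dim(S/I)_t=\Fr(t)$ whenever $|t-\rho|>r\omega$, and $r\omega=O(D^\eta)$.
\end{proof}

\end{document}
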